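\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\BB{\mathbf B}
\def\eps{\varepsilon}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\len{\operatorname{len}}
\def\inte{\operatorname{int}}
\def\step#1#2{\par\medskip\noindent{\bf Step #1. #2. }}

\begin{document}

\title[Strict limits of BV homeomorphisms in three dimensions]{Classification of strict limits of BV homeomorphisms in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the strict limits of $BV$ homeomorphisms of a three-dimensional cube. The planar no-crossing condition is replaced by a \emph{no-knotting} condition, which involves only the restrictions of the map to one-dimensional grids. We show that a map is a strict limit of homeomorphisms if and only if it satisfies this condition, and that it is then an area-strict limit of diffeomorphisms. The same condition describes the strong closure of diffeomorphisms in $W^{1,p}$ for $1\le p<2$. The method also solves the three-dimensional Ball--Evans problem in $BV$: every $BV$ homeomorphism between bounded domains of $\R^3$ is an area-strict limit of diffeomorphisms.
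\end{abstract}

\maketitle

\section{Introduction}

A minimizing sequence of injective deformations need not have an injective limit. For this reason nonlinear elasticity asks for a description of the limits of homeomorphisms. A closely related question, the Ball--Evans problem \cite{B,H}, is whether a homeomorphism can be approximated by diffeomorphisms in the topology of the energy. For planar Sobolev maps the Ball--Evans problem was solved in \cite{IKO,HP}. The limits were described by Iwaniec and Onninen \cite{IO} for $p\ge2$ and by De Philippis and Pratelli \cite{PP} for all $p\ge1$. The description in \cite{PP} is the \emph{no-crossing} condition: on grids, the map can be approximated by embeddings.

To allow for fractures one passes to $BV$. Recall that $f_k\to f$ \emph{strictly} in $BV(\Omega,\R^n)$ if $f_k\to f$ in $L^1$ and $|Df_k|(\Omega)\to|Df|(\Omega)$, where matrices carry the Euclidean norm. The convergence is \emph{area-strict} if $f_k\to f$ in $L^1$ and the quantities $\int_\Omega\sqrt{1+|\nabla f_k|^2}+|D^sf_k|(\Omega)$ converge to that of $f$. This is the stronger notion, and for a limit in $W^{1,1}$ it is convergence in norm. Pratelli and Radici \cite{PR} approximated planar $BV$ homeomorphisms area-strictly by diffeomorphisms. The limits of planar $BV$ homeomorphisms were studied in \cite{CHKR}, and Campbell, Kauranen and Radici \cite{CKR,CKR2} classified the strict and the area-strict ones by a $BV$ version of the no-crossing condition.

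Much less is known in the physical dimension. Piecewise affine homeomorphisms can be smoothed \cite{CDV}, and the recent preprints \cite{O1,O2} solve the Ball--Evans problem in $W^{1,p}$ for $1\le p<\infty$. Petr \cite{P} proved that the Jacobian of a $BV$ homeomorphism, or of a weak-$*$ limit of such maps, does not change sign. Weak and strong limits are known to differ in $W^{1,2}$ \cite{DHM}. We are not aware of an approximation theorem for $BV$ homeomorphisms in $\R^3$, nor of a classification of their limits.

The no-crossing condition is void in space, since every map of a graph into $\R^3$ can be perturbed to an embedding. We show that the obstruction which takes its place is knotting. Roughly speaking, $f$ satisfies the \emph{no-knotting $BV$} (NKBV) condition if its restriction to almost any grid is a limit, in position and in length, of \emph{unknotted} polygonal embeddings of the grid (see Definition~\ref{DefNK}). Throughout, $Q=(-1,1)^3$.

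\begin{thm}\label{main}
Let $f\in BV(Q,\R^3)$ have the identity as its trace on $\partial Q$. The following are equivalent.
\begin{enumerate}
\item[(i)] $f$ is a strict limit of $BV$ homeomorphisms of $\overline Q$ equal to the identity on $\partial Q$.
\item[(ii)] $f$ satisfies the NKBV condition.
\item[(iii)] $f$ is an area-strict limit of smooth diffeomorphisms of $Q$ equal to the identity near $\partial Q$.
\end{enumerate}
If $f\in W^{1,p}(Q,\R^3)$ with $1\le p<2$, they are also equivalent to
\begin{enumerate}
\item[(iv)] $f$ is a strong $W^{1,p}$ limit of such diffeomorphisms.
\end{enumerate}
\end{thm}

For homeomorphisms no assumption on the boundary is needed.

\begin{thm}\label{BE}
Let $\Omega,\Delta\subset\R^3$ be bounded domains and let $f\in BV(\Omega,\R^3)$ be a homeomorphism of $\Omega$ onto $\Delta$. Then there are smooth diffeomorphisms of $\Omega$ onto $\Delta$ converging to $f$ area-strictly. If $f\in W^{1,p}$ with $1\le p<2$, they can be chosen to converge in $W^{1,p}$.
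\end{thm}

The last sentence of Theorem~\ref{BE} is contained in \cite{O1}, which we do not use. Theorem~\ref{BE} fails in every dimension $n\ge4$, by the examples of \cite{HV,CHT}. Convergence of lengths is part of the NKBV condition, and we do not know whether it can be dropped. In particular, we make no claim about weak limits, or about the coordinatewise variant of strict convergence used in \cite{CKR}.

Let us describe the proof that (ii) implies (iii). The planar arguments rest on extension theorems for Jordan curves, which are not available here. Instead we use the fact that, for $p<2$, the behaviour of a homeomorphism inside a face or a cube can be squeezed into a set of negligible energy. The device comes from the theory of manifold-valued Sobolev maps \cite{Be}. It bounds the energy by a multiple of the lengths of the edges, which suffices wherever $f$ has little energy.

To get the right energy we distinguish points by the rank $d$ of $Df$. We collapse the directions in which $f$ is almost constant and are left with finitely many $d$-dimensional slices. For $d=1$, which by Alberti's theorem \cite{A} includes the singular part, control of lengths is enough. For $d=2,3$ the approximation must be made affine on most of each slice. The difficulty is that several slices may have the same image, and their grids may then be woven into each other. Proposition~\ref{flat} shows that unknotted grids can nevertheless be pulled apart and flattened, without moving the rest of the grid. Its proof uses the classical cut-and-paste methods for surfaces in $3$-manifolds \cite{Hem}. The use of a generic grid in the target follows \cite{PP,CKR}.

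The paper is organized as follows. Section 2 collects known facts and two elementary lemmas. In Section 3 we introduce the NKBV condition and prove the two topological results. Sections 4 and 5 contain the proofs of Theorems~\ref{main} and~\ref{BE}.

\section{Preliminaries}

Fix $1\le p<2$. The map $f$ is in $BV$ if $p=1$ and in $W^{1,p}$ if $p>1$. Put $\Phi(\xi)=(1+|\xi|^2)^{p/2}$ and
$$
\mu=\Phi(Df):=\Phi(\nabla f)\mathcal L^3+|D^sf|,\qquad \E(f,A)=\mu(A).
$$
The energy $\E(g,\sigma)$ of a map on a segment or a polygon $\sigma$ is defined in the same way, using tangential derivatives. By $|Dg|^p$ we mean the measure $|Dg|$ if $p=1$ and $|\nabla g|^p\mathcal L^3$ if $p>1$. We write $\len(g,e)$ for the variation of $g$ on a segment $e$, and $g^i$ for the components of $g$.

\subsection{Strict convergence and restrictions to segments}

\begin{lemma}\label{crit}
If $h_k\to f$ in $L^1(\Omega)$ and $\limsup\E(h_k,\Omega)\le\E(f,\Omega)$, then $h_k\to f$ area-strictly. If $f,h_k\in W^{1,p}$, then $h_k\to f$ in $W^{1,p}$.
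\end{lemma}
\begin{proof}
The energies converge by lower semicontinuity. For $p>1$ apply the uniform convexity of $L^p$ to $(1,Dh_k)$. For $p=1$ and $f\in W^{1,1}$, Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} gives $\int|Dh_k-G|\to\int|Df-G|$ for every bounded continuous $G$, and we let $G\to Df$ in $L^1$.
\end{proof}

Suppose that continuous maps $H_k$ converge strictly to $f$ on a segment. Then the values at the endpoints converge, and so do the variations of the components. Moreover, $\limsup\|H_k-f\|_\infty$ is at most twice the largest jump of $f$. To see this, cut the segment into short pieces at continuity points of $f$ and use \cite[Lemma 2.2]{CKR}, which says that the convergence is strict on each piece. By Jensen's inequality,
\begin{equation}\label{jensen}
|e|\,\Phi\big(\len(g,e)/|e|\big)\le\E(g,e).
\end{equation}

Let $z$ be a random vector with a smooth density $\varphi_R\le CR^{-3}$ supported in $B(0,R)$. For a measure $m$ let $m_R(x)=\int\varphi_R(y-x)\,dm(y)$, a continuous function. If $\gamma$ is a piecewise affine map of a segment $e$, slicing \cite[Section 3.11]{AFP} gives
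\begin{equation}\label{slice}
\text{mean of }\ \E\big(f(\gamma+z),e\big)=\int_e\big[\Phi(Df\,\gamma'(x))\big]_R(\gamma(x))\,d\mathcal H^1(x).
\end{equation}
The same holds with $|\cdot|^p$ in place of $\Phi$. If only the energy at points where $\gamma(x)+z$ lies in a given Borel set is counted, the measure on the right is restricted to that set.

\subsection{Piecewise linear homeomorphisms}

PL means piecewise affine on a locally finite triangulation. We use general position, collars and the following facts; see \cite{Mo,RS}.

\begin{enumerate}
\item[(T1)] (Alexander) A PL $2$-sphere in $\R^3\cup\{\infty\}$ bounds a PL ball on each side. A PL homeomorphism between the boundaries of two PL balls extends to the balls by coning.
\item[(T2)] (Moise \cite[Chapter 36]{Mo}; see \cite{Ha} for the relative form) Let $g$ be an embedding of an open set $U\subset\R^3$ into $\R^3$ and let $\delta$ be a positive continuous function on $U$. There is a PL homeomorphism $g_1:U\to g(U)$ with $|g_1-g|<\delta$. If $g$ is PL near a relatively closed set, we can take $g_1=g$ on that set.
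\item[(T3)] (Whitehead \cite[Sections 8, 9]{Mu}) Suppose that a homeomorphism of a polytope is the identity on the boundary and a smooth embedding on each simplex of a triangulation. Then it is a $W^{1,\infty}$ limit of PL homeomorphisms which are the identity on the boundary.
\item[(T4)] If $u$ is PL and $\psi_k\to\psi$ in $W^{1,\infty}$ on a polytope, then $u\circ\psi_k\to u\circ\psi$ in $W^{1,p}$. Indeed, at almost every point where $\psi$ lies in a given simplex of the triangulation of $u$, $D\psi$ is tangent to that simplex, and the adjacent affine pieces of $u$ agree on its tangent space.
\end{enumerate}

\begin{thm}[{\cite[Theorem A]{CDV}}]\label{smooth}
Let $h:\Omega\to\Delta$ be a PL homeomorphism between domains of $\R^3$ and let $\eta>0$. There is a smooth diffeomorphism $\tilde h:\Omega\to\Delta$ with $\|\tilde h-h\|_{L^\infty}+\|D\tilde h-Dh\|_{L^p}<\eta$.
\end{thm}

The construction in \cite{CDV} is local: $h$ has to be changed only in thin neighbourhoods of the faces, edges and vertices along which it is not smooth. Thus $\tilde h$ is the identity outside a compact subset of $\Omega$ if $h$ is.

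\subsection{Shortening and extension}

\begin{lemma}\label{short}
Let $\sigma\subset\R^3$ be a convex polytope, $q\in\inte\sigma$ and $\eta>0$. Let $K\subset\sigma$ be a finite polygonal graph which meets $\partial\sigma$ only in vertices of degree one. There is a PL homeomorphism of $\sigma$, fixing $\partial\sigma$, under which each edge $\gamma$ of $K$ has an image of length at most $\eta+\sum_{b\in\gamma\cap\partial\sigma}|b-q|$.
\end{lemma}
\begin{proof}
Take a collar of $\partial\sigma$ in which $K$ is a product. Map it onto the region between $\partial\sigma$ and $\sigma_\delta=q+\delta(\sigma-q)$, sending the arcs of $K$ to radial segments. The rest of $\sigma$ is a ball, which we map onto $\sigma_\delta$ by a fixed PL homeomorphism scaled by $\delta$. Let $\delta$ be small.
\end{proof}

A \emph{cell complex} is a locally finite partition of a set into relatively open convex polytopes, the closure of each being a union of cells. The \emph{shape} of a cell is the ratio of its diameter to its inradius.

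\begin{lemma}\label{fill}
Let $u$ be a PL map on a cell complex $\K$ in $\R^3$, and let $\eta_\sigma>0$ for each cell $\sigma$. Every PL homeomorphism of a closed subcomplex $\K_0$ which preserves its cells extends to a cell-preserving PL homeomorphism $S$ of $\K$ such that, for the cells outside $\K_0$,
\begin{align}
\E(u\circ S,e)&\le|e|\,\Phi\big(\len(u,e)/|e|\big)+\eta_e&&\text{if }\dim e=1,\label{fill1}\\
\E(u\circ S,\sigma)&\le C\diam\sigma\;\E(u\circ S,\partial\sigma)+\eta_\sigma&&\text{if }\dim\sigma=2,3.\label{fill2}
\end{align}
The constant $C$ depends only on $p$ and the shape of $\sigma$.
\end{lemma}
\begin{proof}
On an edge, reparametrize $u$ with almost constant speed. Suppose $S$ is defined on the boundary of a cell $\sigma$ of dimension $k\ge2$. Extend it by coning and call the resulting composition $u_1$. Let $q$ be the centre of an inscribed ball. Precompose $u_1$ with the map
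$$
q+s(b-q)\mapsto q+\chi(s)(b-q),\qquad b\in\partial\sigma,\ 0\le s\le 1,
$$
where $\chi$ interpolates linearly between $\chi(0)=0$, $\chi(\delta)=1-\kappa$ and $\chi(1)=1$. The energy on $\{s<\delta\}$ is $O(\delta^{k-p})$, uniformly in $\kappa$. As $\kappa\to0$, the energy on $\{s>\delta\}$ tends to that of the $0$-homogeneous extension of $u_1|_{\partial\sigma}$. The latter is at most $C\diam\sigma\,\E(u_1,\partial\sigma)\int_0^1s^{k-1-p}\,ds$, and the integral is finite because $p<2$. By (T3) and (T4) the radial map can be replaced by a PL one.
\end{proof}

\section{The NKBV property for $BV$ maps}

Maps of $Q$ whose trace is the identity are extended to $\R^3$ by the identity.

\begin{definition}[No-knotting $BV$ condition]\label{DefNK}
A map $f\in BV(Q,\R^3)$ whose trace is the identity satisfies the \emph{NKBV condition} if the following holds. For every finite family $\Gamma$ of segments and almost every $z\in\R^3$ there are PL homeomorphisms $H_k$ of $\R^3$, equal to the identity outside $Q$, such that $H_k\to f$ strictly on $e+z$ for every $e\in\Gamma$.
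\end{definition}

Nothing is required of $H_k$ away from the graph $\Gamma+z$. Its existence only expresses that the approximating embedding of the graph is unknotted, that is, ambient isotopic to the inclusion.

\subsection{Homeomorphisms on grids}

We first show that a homeomorphism which is rectifiable on a graph can be made PL without increasing lengths.

\begin{lemma}\label{tight}
Let $g:\Omega\to\Delta$ be a homeomorphism between open subsets of $\R^3$. Let $\Gamma$ be a locally finite family of segments in $\Omega$, on each of which $g$ has finite length. Given $\eta>0$ and $\eta_e>0$, there is a PL homeomorphism $H:\Omega\to\Delta$ with $|H-g|<\eta$ and $\len(H,e)\le\len(g,e)+\eta_e$ for all $e\in\Gamma$. If $\Omega=\R^3$ and $g$ is the identity outside a compact subset of $Q$, then $H$ can be taken to be the identity outside $Q$.
\end{lemma}
\begin{proof}
\step{1}{Choice of an arrival grid}
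We may assume that the segments meet only at endpoints. Choose $\kappa_e>0$ with $\sum\kappa_e/\eta_e$ very small. Cut each $e$ into pieces $I=[a_I,b_I]$ so that
$$
\sum_{I\subset e}\sum_{i=1}^3\big(\len(g^i,I)-|g^i(b_I)-g^i(a_I)|\big)<\kappa_e.
$$
Let $A_{I,i}$ be the set of points of $I$ at which $g^i$ takes a value that it also takes elsewhere on $I$. By the Banach indicatrix formula, the variation of $g^i$ on $A_{I,i}$ is at most twice the corresponding term of this sum. Let $V$ be a neighbourhood of the endpoints of the pieces with $\len(g,e\cap V)<\kappa_e$ for all $e$.

Take a $\frac1{100}$-Lipschitz function $\ell:\Delta\to(0,\eta/100)$ so small that the balls $B(y,10\ell(y))$ lie in $\Delta$, and that such a ball which meets $g(I\setminus V)$ meets neither the image of another piece nor that of an endpoint. Translate the dyadic lattice by a uniformly random vector in $[0,1]^3$. Tile $\Delta$ by the maximal cubes whose side is at most the value of $\ell$ at their centre. Almost surely $g(\Gamma)$ meets the boundaries of the cubes in a locally finite set of \emph{crossings}. These are not images of endpoints, do not lie on edges of the cubes, and at each of them the curve passes from one cube to another. For a Borel set $A\subset I$, consider the crossings in $g(A)$ on faces orthogonal to the $i$-th axis. The sum of $\ell$ over them has mean at most $C$ times the variation of $g^i$ on $A$.

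Call a cube \emph{simple} if $g(\Gamma)$ meets it in a single arc joining two crossings and coming from one piece, and \emph{crowded} if $g(\Gamma)$ meets it in any other way. If a crowded cube meets $g(I\setminus V)$, then it is visited only by $I$, and at least twice. Every crossing on it, except the first and the last, then lies on a plane which $g(I)$ meets twice, and so comes from the corresponding set $A_{I,i}$. Hence the sum of $\ell$ over the crossings of $e$ on crowded cubes has mean at most $C\kappa_e$. Fix a translation for which this sum is at most $\eta_e/100$ for every $e$.

\step{2}{A PL map with the same crossings}
Apply (T2) on $\Omega$ minus the preimages of the crossings. Choose the error to tend to zero at these points, and on $\Gamma$ to be smaller than the distance from $g$ to the boundaries of the cubes. We obtain a homeomorphism $g_1:\Omega\to\Delta$ with the same crossings, which is PL except at their preimages.

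Let $x\in e$ be such a preimage. Let $W$ be a tiny cube centred at $g(x)$, and let $W_0$ be the square in which the face through $g(x)$ bisects it. Then $B=g_1^{-1}(W)$ is a PL ball. The set $D=g_1^{-1}(W_0)$ is a disc in $B$ which is polyhedral except at $x$ and meets $\Gamma$ only at $x$. Take a small cube $b\subset\inte B$ centred at $x$ with $\partial b$ transversal to $D$, and let $e\cap\partial b=\{a^+,a^-\}$.

The component of $D\setminus\inte b$ containing $\partial D$ is a disc with holes, and only one hole contains $x$. The other holes miss the line containing $e$. Their boundaries therefore do not link this line, and do not separate $a^+$ from $a^-$ in $\partial b$. Close each hole by the disc in $\partial b$ which has the same boundary and does not contain $a^-$. Push these discs radially into $b$, nested ones to different depths. The result is a PL disc $D'\subset B$ with $\partial D'=\partial D$ which meets $e$ at most once.

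By (T1) we can redefine $g_1$ on $B$ as a PL homeomorphism onto $W$ with the same boundary values, taking $D'$ to $W_0$. Doing this for every $x$, we get a PL homeomorphism $g_2$ with the same sequence of crossings as $g$, each moved as little as we wish.

\step{3}{Shortening}
Apply Lemma~\ref{short} to $g_2(\Gamma)$ in every cube. In a simple cube take $q$ near the midpoint of the two crossings. The new arc is then, up to an arbitrarily small error, no longer than the corresponding arc of $g$. In a crowded cube each crossing contributes at most $2\ell$. The resulting map $H$ is as required.

For the last statement, choose a closed cube $Q'\subset Q$ whose interior contains the compact set. Take $\ell$ small, keep $g$ unchanged outside $Q'$ in (T2), and treat only the crossings and cubes which meet $Q'$.
\end{proof}

\subsection{Flattening unknotted grids}

Let $d\in\{2,3\}$ and let $M\ge10$ be an integer. The planes $\{y_i=k\}$, with $i\le d$ and $k\in\Z$, cut the \emph{box}
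$$
\BB=[0,M]^d\times[0,1]^{3-d}
$$
into unit cubes, which we call \emph{chambers}. The faces of chambers lying on these planes are \emph{walls}, and the intersection of two of the planes with $\BB$ is a \emph{line}. Divide $\Sigma=[-\frac12,M+\frac12]^d$ into unit cubes with vertices in $(\frac12+\Z)^d$. Let $G$ be the union of their edges, and put $\Sigma_0=[\frac32,M-\frac32]^d$.

\begin{prop}\label{flat}
Let $\phi_1,\dots,\phi_N:\Sigma\to\R^3$ be PL embeddings with disjoint images, in general position with respect to the planes. Let $Z$ be a closed connected polyhedron which contains the complement of a ball and all the $\phi_j(G)$. Assume the following.
\begin{enumerate}
\item[(a)] $Z\cap\phi_j(\inte\Sigma)\subset\phi_j(G)$ for every $j$, and $Z\cap\BB\subset\bigcup_j\phi_j(G)$.
\item[(b)] For each vertex $x$ of $G$ and $i\le d$ we have $|\phi_j^i(x)-x_i|<\frac12$. For each edge $e$ of $G$, the arc $\phi_j(e)$ meets $\{y_i=k\}$ in as many points as $e$ meets $\{x_i=k\}$. If $d=2$, then $0<\phi_j^3<1$ on $G$.
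\end{enumerate}
Then there are a PL homeomorphism $\Psi$ of $\R^3$ and points $h_j\in(0,1)^{3-d}$ such that
\begin{enumerate}
\item[(i)] $\Psi$ is the identity on $Z\setminus\inte\BB$, and $\Psi(Z\cap\BB)\subset\BB$;
\item[(ii)] $\Psi\circ\phi_j$ maps each cell $\sigma$ of $\Sigma_0$ onto $\sigma\times\{h_j\}$;
\item[(iii)] $\Psi(\phi_j(e))\cap\BB$ has length at most $6$ for each edge $e$ of $G$.
\end{enumerate}
\end{prop}

No assumption is made on where the $\phi_j$ send the squares of $\Sigma$.

\begin{proof}
The images under the $\phi_j$ of the squares of $[\frac12,M-\frac12]^d$ will be called \emph{faces}, and their union is $Y$. We are free to move $Y$ by PL homeomorphisms fixing $Z$. We always keep it in general position with respect to the surfaces considered.

The basic move is the following. Suppose a circle in which a face meets a surface bounds a disc $D$ in the face and a disc $D'$ in the surface. Suppose also that $D'$ misses $Z$ and that its interior misses $Y$. The connected set $(Y\cup Z)\setminus D$ lies outside the sphere $D\cup D'$. By (T1) we can move $D$ across the enclosed ball to $D'$, and then slightly off the surface. We call this a \emph{swap}.

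\step{1}{Moving the faces into the box}
The sets $K_j=\phi_j(G)\cap\BB$ are connected, and their union is $Z\cap\BB$. Consider families of disjoint PL balls $B_\alpha\subset\BB$ whose union agrees with $\BB$ near $Z\cap\BB$, each ball containing at least one $K_j$. The box alone is such a family. Take one with the largest number of balls.

Let $D$ be a disc missing $Z$, with boundary on some $\partial B_\alpha$ and interior disjoint from all these spheres. We claim that $\partial D$ bounds a disc in $\partial B_\alpha$ which misses $Z$. If $D\subset B_\alpha$, it cuts $B_\alpha$ into two balls, and by maximality one of them misses $Z$. Otherwise $D$ cuts the complement of $\inte B_\alpha$ in $\R^3\cup\{\infty\}$ into two balls. The set $Z\setminus\inte B_\alpha$ is connected, because a path in $Z$ through $K_j$ can be rerouted along $\phi_j(G\cap\partial\Sigma)$. So again one of the two balls misses $Z$, and the claim follows.

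The boundaries of the faces lie inside the balls, so $Y$ meets the spheres in circles. Take a circle which is innermost on a face. By the claim it bounds a disc in its sphere which misses $Z$. A swap along an innermost circle of $Y$ in that disc reduces the number of circles. After finitely many swaps $Y$ misses the spheres, and hence $Y\subset\inte\BB$.

\step{2}{Minimal position}
Among the positions of $Y$ in $\inte\BB$, take one with the least number of points on the lines and, subject to this, the least number of circles of intersection of faces with the planes. We use the following consequence of (a) and (b):
\begin{itemize}
\item[$(*)$] if $O$ is an open half or quarter of $\BB$ cut out by one or two of the planes, then every point of $Z\cap O$ can be joined to $\partial\BB$ within $Z\cap O$.
\end{itemize}
Indeed, one goes to a vertex and then follows a row of the grid away from the planes.

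\emph{There are no circles.} Suppose that a face meets a plane $\Lambda$ in a circle, and let $D$ be an innermost disc on the face. Together with a disc $D_0\subset\Lambda$ it bounds a ball in one half of $\inte\BB$. By $(*)$ this ball misses $Z$, and so does $D_0$. Thus $Y\cap D_0$ consists of circles. Let $c$ be an innermost one, bounding $D'\subset D_0$ and a disc $D''$ in a face, and perform the swap.

The new disc meets only those lines orthogonal to $\Lambda$ which pass through $D'$, once each. Every such line links $c$, so it met $D''$. If $c$ meets a line, the number of points on lines has therefore decreased. If not, $D'$ lies in one wall; then that number has not increased and the number of circles has decreased. Both cases contradict minimality.

The boundary of a face $F$ meets exactly two planes $\Lambda,\Lambda'$, twice each and alternately. So $F$ meets them in two arcs $\alpha,\alpha'$ which intersect, and it meets no other plane. The points of $\alpha\cap\alpha'$ lie on the line $L=\Lambda\cap\Lambda'$.

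\emph{The arcs intersect only once.} Otherwise there is a disc $D\subset\inte F$ bounded by a subarc of $\alpha$ and a subarc of $\alpha'$, with interior disjoint from both arcs. These subarcs, with a segment of $L$, bound half-discs $D_1\subset\Lambda$ and $D_1'\subset\Lambda'$. The sphere $D\cup D_1\cup D_1'$ bounds a ball in a quarter of $\inte\BB$, and this ball misses $Z$ by $(*)$. So $Y\cap D_1$ consists of arcs with both ends on $L$. An outermost arc cuts off a half-disc which lies in a single wall and contains no other point of $Y$. Pushing the face across it removes two points from $L$ and creates no point on any line, a contradiction.

Thus the planes cut each face into four discs, one in the chamber of each of its vertices.

\step{3}{Straightening}
Let $\BB'=[1,M-1]^d\times[0,1]^{3-d}$. Suppose first that $d=2$. The faces belonging to $\phi_j$ meet each line of $\BB'$ in one point, each wall of $\BB'$ in an arc joining its two lines, and each chamber of $\BB'$ in a disc. Arcs with different $j$ are disjoint, so the $N$ points come in the same order on all lines. Choose heights $h_j\in(0,1)$ in this order.

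If $d=3$, then $N=1$. Indeed, in a chamber of $\BB'$ the horizontal faces belonging to $\phi_1$ form a disc separating the top from the bottom, which the vertical edges belonging to $\phi_2$ would have to cross. Here $Y$ meets each edge of a chamber of $\BB'$ in one point, and each wall in four arcs joining the point of $Z$ to its four sides. It cuts each chamber into eight balls: first by a disc into two, then by two discs into four, then by four discs into eight.

In both cases let $Y^0$ be the union of the flat squares $\sigma\times\{h_j\}$. We define a PL homeomorphism $\Theta$ of $\BB'$ which preserves the chambers and takes each piece of $Y^0\cap\BB'$ onto the corresponding piece of $Y\cap\BB'$. It is defined first on the edges of the chambers, then on the walls by the Schoenflies theorem, then on the pieces of $Y^0$, and finally on the complementary balls by (T1). For $d=2$ we take it to be the identity on the top and the bottom. By coning over successive skeleta, $\Theta$ extends to a homeomorphism of $\BB$ which preserves the chambers and fixes $\partial\BB$. We extend it by the identity.

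After applying $\Theta^{-1}$, property (ii) holds for vertices, edges and squares. For $d=3$ it then holds for cubes, which are determined by their boundaries. Inside $\BB'$ the edges are now straight. Lemma~\ref{short}, applied in the chambers outside $\BB'$, gives (iii). The composition $\Psi$ of all these homeomorphisms satisfies (i).
\end{proof}

\section{Proof of Theorem~\ref{main}}

Clearly (iii) and (iv) each imply (i).

\subsection{Strict convergence implies NKBV}

\begin{proof}
Let $f_k\to f$ be as in (i). Replacing $f_k$ by $\kappa_kf_k(\cdot/\kappa_k)$ with $\kappa_k\uparrow1$, we may assume that each $f_k$ is the identity outside a compact subset of $Q$. Let $e\in\Gamma$ have direction $w$, and let $A$ be a ball containing all $z$ for which $e+z$ meets $\overline Q$. By slicing and Reshetnyak's theorem,
$$
\int_A\len(f_k,e+z)\,dz=\int_e|Df_k\,w|(A+x)\,d\mathcal H^1(x)\longrightarrow\int_A\len(f,e+z)\,dz.
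$$
Along a subsequence, $f_k\to f$ in $L^1(e+z)$ for almost every $z$, so that $\liminf\len(f_k,e+z)\ge\len(f,e+z)$. The two facts together show that the lengths converge in $L^1(A)$. For a further subsequence and almost every $z$, we thus have $f_k\to f$ strictly on $e+z$ for all $e\in\Gamma$. Now apply Lemma~\ref{tight} to $f_k$ and $\Gamma+z$, with errors $1/k$.
\end{proof}

\subsection{Approximation of an NKBV map}

\begin{proof}
Let $f$ satisfy the NKBV condition. It is enough to find, for each $\eps\in(0,1)$, a PL homeomorphism $h$ of $\overline Q$ which is the identity on $\partial Q$ and satisfies
\begin{equation}\label{goal}
\E(h,Q)+\eps^{-1}\|h-f\|_{L^1(Q)}\le\mu(Q)+C\eps.
\end{equation}
Indeed, conjugation by a dilation makes $h$ the identity near $\partial Q$, and Theorem~\ref{smooth} and Lemma~\ref{crit} then give (iii) and (iv). Conjugating $f$ in the same way, we may assume that $f$ and the maps $H_k$ of Definition~\ref{DefNK} are the identity outside a cube $Q_0\Subset Q$. Note that $f$ maps almost every point of $Q$ into $Q$.

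The parameters are chosen in the order
$$
(E,v),\quad M,\quad\eta,\quad U,\quad(P,B_P),\quad R,\quad T,\quad\theta,\quad U',\quad r,\quad z,\quad t,\quad H.
$$
Constants $C$ depend only on $p$ and $\mu(Q)$. Constants $C_1$ may also depend on $(E,v)$, constants $C_2$ on all choices up to $R$, and constants $C_3$ on all choices up to $\theta$. The numbers $M,T,r$ and the side of the cubes $P$ are powers of two.

\step{1}{Choice of frames}
Let $\pi_d$ denote the projection of the target onto its first $d$ coordinates. For a generic choice of orthonormal coordinates in the target, $\pi_2\nabla f$ has rank $2$ at almost every point where $\nabla f$ has rank $2$. We use Alberti's rank-one theorem, Lusin's theorem, and the Lusin approximation of approximately differentiable maps by $C^1$ maps. They give disjoint compact sets $E_1,E_2,E_3\subset Q$, whose union $E$ satisfies $\mu(Q\setminus E)<\eps$, and a map $v\in C^1(\R^3,\R^3)$, such that:
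\begin{itemize}
\item on $E_1$ we have $Df=Df\,(n\otimes n)$ for a continuous unit vector field $n$;
\item on $E_d$, for $d=2,3$, we have $f=v$, $\nabla f=\nabla v$ and $D^sf=0$, and both $\nabla v$ and $\pi_d\nabla v$ have rank $d$;
\item $v(E_2)$ and $v(E_3)$ are disjoint subsets of $Q$.
\end{itemize}
The last property is obtained by shrinking $E_3$. The set $v(E_2)$ is null by the area formula, so its preimage in $E_3$ is null.

Choose $M\ge100$ with $C_1/M<\eps$, and $\eta$ with $C_1M^2\eta<\eps$. Choose open neighbourhoods $U_d\Subset Q$ of the $E_d$ with disjoint closures, such that $v(\overline U_2)$ and $v(\overline U_3)$ are disjoint subsets of $Q$, and such that their union $U$ satisfies $C_1M^2\mu(U\setminus E)<\eps$.

Tile $\overline Q$ by small equal closed cubes $P$. We say that $P$ has \emph{type $d$} if it meets $E_d$, and that it is \emph{passive} if it misses $E$. Let $P$ have type $d$. If the cubes are small enough, then $3P\subset U_d$ and there is a rational matrix $B_P$ with the following properties. We have $|B_P|+|B_P^{-1}|\le C_1$. The last $3-d$ rows of $B_P$ span the kernel $V_P$ of the matrix $B_P'$ formed by the first $d$ rows. Finally, on $3P$,
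\begin{align}
|\pi_d\nabla v-B_P'|&\le\eta&&\text{if }d=2,3,\label{frame}\\
|Df\,w|^p&\le C_1\eta\,\mu+\mu\llcorner(U\setminus E)&&\text{for all unit }w\in V_P.\label{kernel}
\end{align}
For $d=1$ we take $B_P'$ close to $n$. For passive cubes put $B_P=I$.

Let $z$ be random as in \eqref{slice}. Take $R$ much smaller than the side of the cubes $P$ and than the distances of $Q_0$ and $v(U_2\cup U_3)$ from $\partial Q$. Take it also so small that
\begin{equation}\label{Rsmall}
\int_Q\mu_R\le\mu(Q)+\eps,\qquad\sum_{P\text{ passive}}\int_P\mu_R\le2\eps,
\end{equation}
and that $\|f(\cdot+z)-z-f\|_{L^1(Q)}$ has mean at most $\eps^2$.

\step{2}{Collapsing and choice of grids}
In each $P$ we use the coordinates $y=B_Px$. A \emph{period cell} $\Pi$ is a cube of the lattice $T\Z^3$, in these coordinates, which lies in the interior of $P$. It has the type of $P$. Its \emph{core} is the set where $\dist_\infty(y,\partial\Pi)\ge T/M$. Let $N$ be the number of period cells.

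Define $\rho:\overline Q\to\overline Q$ as follows. In a period cell of type $d$, say $\Pi=[0,T]^3$, it keeps $y_1,\dots,y_d$ and moves each $y_j$ with $j>d$ towards $T/2$ by
$$
\min\{|y_j-T/2|,\ M\dist_\infty(y,\partial\Pi)\}.
$$
Elsewhere $\rho$ is the identity. This map is PL, $|D\rho|\le C_1M$, and $D\rho-I$ takes values in $V_P$. On the core, $\rho$ is the orthogonal projection along $V_P$ onto a $d$-dimensional \emph{slice} $X_\Pi$. In the coordinates $y$, on each affine piece, $D\rho$ has nonnegative diagonal, and its off-diagonal entries lie in one column. So for $s<1$ the map $\rho_s=(1-s)\mathrm{id}+s\rho$ has positive Jacobian. Being PL and the identity on $\partial\Pi$, it is a homeomorphism.

Choose $\theta$ with $C_1NM^3\theta<1$. The measure $\nu=|D(f-v)|^p$ vanishes on $E_2\cup E_3$. So there is an open set $U'$ with $E_2\cup E_3\subset U'\subset U_2\cup U_3$ and
\begin{equation}\label{Uprime}
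C_3\big(\nu(U')+|U'\setminus E|\big)<\eps.
\end{equation}

For small $r$ we define a cell complex $\K$ on $\overline Q$. In the interior of the union of the period cells we use the cubes of the lattice $r\Z^3$, in the coordinates $y$, and their faces. The rest of $\overline Q$ is cut by all the planes $\{x_i\in r\Z\}$ and $\{(B_Px)_i\in r\Z\}$, for all $P$. The matrices are rational, so this arrangement is a dilate of a fixed periodic one. Hence only finitely many cells occur up to translation and dilation, independently of $r$ and $T$. The $3$-cells whose closure meets this remaining part are called \emph{interface cells}. Their total volume is at most $C_2T$. Let $\Gamma$ be the image under $\rho$ of the edges of $\K$. It is connected, and it misses the interior of every $d$-dimensional lattice cell of a slice of type $d\ge2$.

A cube $\sigma$ of $\K$ in a core of type $d$ is \emph{kept} if $d=1$, or if $d\ge2$ and $\rho(\sigma)+z$ meets $E_d$. Let $X^d$ be the union of the sets $\rho(\sigma)+z$ over the kept cubes of type $d$. We take $r$ so small that $X^2\cup X^3\subset U'$.

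Finally let $\ell_3\to0$ through powers of two, and put $\ell_2=\ell_3^2=t$. Thus
$$
\ell_d^{\,d-1}=t\qquad\text{for }d=2,3.
$$
The \emph{fine edges} of a slice of type $d\ge2$ are its edges in the lattice $\ell_d\Z^d$. Neither $\Gamma$ nor the fine edges depend on $z$. For almost every $z$, Definition~\ref{DefNK} therefore applies, for every $t$, to the family formed by the segments of $\Gamma$ and all fine edges. We let $H=H_k$ for a very large $k$.

Below, $o(1)$ tends to zero as $t\to0$ with $z$ fixed. Errors which come from the difference between $H$ and $f$ on this grid, or from the numbers $\eta_\sigma$ in Lemma~\ref{fill}, can be made arbitrarily small once $z$ and $t$ are fixed. We omit them.

\step{3}{Basic estimates on the grids}
For an edge $e$, a $2$-cell $F$ and a $3$-cell $\sigma$ of $\K$ put
\begin{gather*}
a(e)=\E\big(f(\rho+z),e\big),\qquad a(\sigma)=r\sum_{F\subset\partial\sigma}a(F),\\
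a(F)=r\sum_{e\subset\partial F}a(e)+\ell_d\sum_{\text{fine }e\subset\rho(F)}\E(f,e+z).
\end{gather*}
The last sum is present only when $F$ lies in a core of type $d\ge2$ and $\rho(F)$ is two-dimensional. Let $C(\sigma)$ stand for $C_2$ on interface cells, for $C$ on the other cells of passive cubes, and for $C_1$ otherwise. We claim that, if $T$ is small,
\begin{equation}\label{coarse}
\text{mean of }\sum_{\sigma\text{ not kept}}C(\sigma)a(\sigma)\le C\eps.
\end{equation}
By \eqref{slice}, the mean of each $a(\sigma)$ is bounded by $r^3$ times values of mollified measures near $\sigma$. These are continuous functions which do not depend on $T$. So sums of such means are bounded by the corresponding integrals, up to errors which vanish as $T\to0$, uniformly in $r$ and $t$.

The interface cells contribute at most $C_2T$, and the passive cubes at most $C\eps$ by \eqref{Rsmall}. For an edge with unit tangent $\tau$ in a period cell of type $d$, \eqref{kernel} gives
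$$
\Phi(Df\,D\rho\,\tau)\le C_1\mu+C_1M^2\mu\llcorner(U\setminus E)\quad\text{on }3P.
$$
The complement of the core takes up a fraction at most $6/M$ of the period cell. The cubes outside the cores thus contribute at most $C_1/M+C_1M^2\mu(U\setminus E)$. If a cube in a core is not kept, then $\rho(\sigma)+z\subset U\setminus E$, so these cubes contribute at most $C_1\mu(U\setminus E)$. This proves \eqref{coarse}. In the same way, $\sum a(\sigma)$ over all $3$-cells has mean at most $C_2$.

From now on $\Gamma$ and the fine edges denote their translates by $z$. For a fine edge $e$ let $\nu(e)=\int_e|(f-v)'|^p$, understood as the variation if $p=1$. Let $n(e)$ be the number of its endpoints outside $E$, and put
$$
I_t=t\sum_{d=2,3}\ \sum_{e\subset U'}\big(\nu(e)+\ell_d\,n(e)\big),
$$
the inner sum being over the fine edges of type $d$. There are at most $C_3\ell_d^{-d}$ of them. So by \eqref{slice} and \eqref{Uprime} the mean of $C_3I_t$ is at most $\eps$.

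A fine edge $e\subset X^d$ is \emph{regular} if $n(e)=0$ and $\len(f-v,e)\le\theta\ell_d$. On a regular edge,
\begin{equation}\label{regular}
|H-v|\le4\theta\ell_d,\qquad\len(H,e)\le C_1\ell_d.
\end{equation}
Let $m_d$ be the number of irregular edges in $X^d$. Let $L$ be the total length of the images under $H$ of $\Gamma$ and of all irregular edges. By H\"older's inequality, an irregular edge has $n(e)\ge1$ or $\nu(e)\ge\ell_d/C_3$. Also $\len(H,e)\le C_1\ell_d+\nu(e)$, and $\Gamma$ does not depend on $t$. Hence
\begin{equation}\label{irregular}
\ell_d^{\,d}m_d+tL\le C_3I_t+o(1).
\end{equation}

\step{4}{Choice of boxes}
Fix $d\in\{2,3\}$ and write $\ell=\ell_d$. Let $c_1,c_2,\dots$ be the closed $d$-dimensional cells of side $r$ which form $X^d$. By \eqref{frame}, $\pi_dv$ is injective on each translated slice, so it is at most $N$-to-one on $X^d$. If $d=2$, then $v(c_i)$ is the graph of a $C^1$ function $g_i$ over $\pi_2v(c_i)$, and $|\nabla g_i|\le C_1$.

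Tile $\R^d$ by cubes $W$ of side $10(M+4)\ell$. We say that $c_i$ \emph{lies over} $W$ if $W\subset\pi_dv(c_i)$. We call $W$ \emph{clean} if it misses all the sets $\pi_dv(\partial c_i)$ and, in case $d=2$, any two cells lying over it satisfy either
$$
|g_i-g_j|\le\ell\ \text{ and }\ |\nabla g_i-\nabla g_j|\le\eta\ \text{ on }W,
$$
or $|g_i-g_j|\ge100\ell$ on $W$. We have $\nabla g_i=\nabla g_j$ almost everywhere on $\{g_i=g_j\}$. So almost every point of $\R^d$ lies in a clean cube for all small $t$, and the part of $X^d$ mapped into cubes which are not clean has measure $o(1)$.

If $d=2$, the first alternative divides the cells lying over a clean $W$ into \emph{clusters}. For each cluster let $A$ be the affine function tangent to one of its $g_i$ at the centre of $W$. For small $t$, every $g_i$ in the cluster satisfies $|g_i-A|\le2\ell$ and $|\nabla g_i-\nabla A|\le2\eta$ on $W$. Put
$$
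\BB^+=\{(y',y_3):y'\in W,\ |y_3-A(y')|\le5\ell\}.
$$
If $d=3$, all the cells lying over a clean $W$ form one cluster, and $\BB^+=W$. The regions $\BB^+$ lie close to $v(U_d)$. In particular they lie in $Q+z$, and all of them, for both values of $d$, have disjoint interiors.

Call a cluster \emph{spoiled} if $\BB^+$ meets the image under $H$ of $\Gamma$ or of an irregular edge of either type, or if an irregular edge meets one of its sets $c_i\cap(\pi_dv)^{-1}(W)$. An irregular edge $e\subset X^d$ spoils at most $C_3(1+\len(H,e)/\ell)$ clusters.

Next consider the image under $H$ of the union of $\Gamma$ and the fine edges of $X^{d'}$, where $\{d,d'\}=\{2,3\}$. This set is connected, and its diameter is bounded below. By \eqref{regular}, its regular edges stay at a fixed distance from $v(U_d)$. So if it meets $\BB^+$, then length at least $\ell$ of the curves counted in $L$ lies within distance $\ell$ of $\BB^+$. Each point is that close to at most $C_3$ regions. Altogether at most $C_3(m_d+L/\ell)$ clusters are spoiled. By \eqref{irregular}, the part of $X^d$ which belongs to spoiled clusters has measure at most
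\begin{equation}\label{spoiled}
C_3\ell^d(m_d+L/\ell)\le C_3I_t+o(1).
\end{equation}

\step{5}{Flattening}
Take a cluster which is not spoiled. We use affine coordinates in the target in which $W=[-2,M+2]^d$ and $\BB^+=W\times[0,1]^{3-d}$, so that the unit of length is $10\ell$. In each cell $c_i$ of the cluster choose a fine vertex whose image under $\pi_dv$ is closest to $(\frac12,\dots,\frac12)$. Let $a_i$ be the affine parametrization of the plane of $c_i$ which sends $(\frac12,\dots,\frac12)$ to this vertex and satisfies $B_P'Da_i=10\ell I$. By \eqref{frame} and the choice of $\eta$,
\begin{equation}\label{close}
a_i(x)\in\inte c_i\quad\text{and}\quad|\pi_dv(a_i(x))-x|_\infty\le\tfrac1{10}\qquad\text{for }x\in[-1,M+1]^d.
\end{equation}
Likewise $c_i\cap(\pi_dv)^{-1}(W)\subset a_i([-3,M+3]^d)$. We call $a_i(\Sigma)$ a \emph{patch} and $a_i(\Sigma_0)$ a \emph{block}. The patches are disjoint. Each edge of $a_i(G)$ is the union of ten regular edges. By \eqref{spoiled}, the union $X^d_0$ of the blocks satisfies
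\begin{equation}\label{blocks}
\mathcal H^d(X^d\setminus X_0^d)\le C_1M^{-1}\mathcal H^d(X^d)+C_3I_t+o(1).
\end{equation}

In the interior of each patch, delete the fine edges which are not part of $a_i(G)$. Let $Z$ be the image under $H$ of the union of $\Gamma$, the remaining fine edges of $X^2\cup X^3$, and the complement of $Q+z$. This is a closed connected polyhedron. We apply Proposition~\ref{flat} to the maps $\phi_i=H\circ a_i$ of the cluster, after shifting the box and the planes by a vector $\omega\in[-\frac1{10},\frac1{10}]^d$.

Since the cluster is not spoiled, only regular edges can be mapped into the box. By \eqref{regular}, \eqref{close} and the injectivity of $\pi_dv$ on $c_i$, they belong to the grids $a_i(G)$ of this cluster. This gives (a). The same estimates give (b), except that an edge in the $k$-th direction might cross its plane more than once. Along such an edge $v^k$ is monotone, so the variation of $H^k$ exceeds its increment by at most $3\theta$ in our units. The levels which $H^k$ attains more than once on the edge thus have measure at most $3\theta$. There are at most $CNM^3$ edges. By the choice of $\theta$, (b) holds for a set of $\omega$ of positive measure, and we pick one which also gives general position.

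We replace $H$ by $\Psi\circ H$, add the images of the flattened blocks to $Z$, and pass to the next cluster. The boxes are disjoint, so the hypotheses for the remaining clusters are not affected, and neither are the blocks already flattened. At the end we have a PL homeomorphism $\tilde H$. It agrees with $H$ outside $Q+z$, on $\Gamma$, and on the fine edges of $X^2\cup X^3$ outside the open patches. The edges of the grids $a_i(G)$ have images of length at most $C_1\ell_d$.

\step{6}{Extension and energy estimates}
For $d=2,3$ divide $X^d$ into the cells of $a_i(\Sigma)$ inside the open patches and the fine lattice cells elsewhere. Divide $X^1$ into its edges of side $r$. By Proposition~\ref{flat}(ii), each block has a cell-preserving PL homeomorphism whose composition with $\tilde H$ is the affine map $a_i(x)\mapsto(x+\omega,h_i)$. Extend these by Lemma~\ref{fill} to a homeomorphism $S_X$ of $X^1\cup X^2\cup X^3$, and put $w=\tilde H\circ S_X$.

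On a block, $Dw$ is within $C_1\eta$ of the tangential derivative of $v$, by \eqref{frame} and the choice of $A$. So $\Phi(Dw)\le\Phi(\nabla v)+C_1\eta$ there. The edges of the grids $a_i(G)$ have energy at most $C_1\ell_d$. By \eqref{fill1} and \eqref{jensen}, every other edge satisfies $\E(w,e)\le\E(f,e)$, and for $d\ge2$ this is at most $C_1(\ell_d+\nu(e))$. Hence, by \eqref{fill2},
\begin{equation}\label{rest}
\E(w,X^d\setminus X_0^d)\le C_1\mathcal H^d(X^d\setminus X^d_0)+C_1I_t\qquad(d=2,3).
\end{equation}

The union of the kept cubes in a core is the product of its image under $\rho$ with a cube in $V_P$. On it we let $S$ be the product of $S_X$, translated back by $z$, with the identity. On $\partial Q$ we let $S$ be the identity. Extend $S$ to $\K$ by Lemma~\ref{fill}, applied to $u=\tilde H(\rho+z)-z$, and set $h=u\circ S$.

On the kept cubes $h=w(\rho+z)-z$, and $\rho$ is an orthogonal projection. Let $\beta_\Pi$ be the area of the cross-section of a core of type $1$. By \eqref{blocks} and \eqref{rest}, the energy of $h$ on the kept cubes is at most $J+C\eps+C_3I_t+o(1)$, where
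$$
J=\sum_{\Pi\text{ of type }1}\beta_\Pi\,\E(f,X_\Pi+z)+\int_{\text{cores of type }2,3}\Phi\big(\nabla v(\rho(x)+z)\big)\,dx.
$$
On $U_2\cup U_3$ we have $\Phi(\nabla v)\mathcal L^3\le\mu+C_1\mu\llcorner(U\setminus E)$. By \eqref{slice} and \eqref{Rsmall}, for small $T$ the mean of $J$ is therefore at most
$$
\int_{\text{cores}}\big(\mu+C_1\mu\llcorner(U\setminus E)\big)_R(\rho(x))\,dx\le\mu(Q)+C\eps.
$$

Every edge of $\K$ satisfies $\E(h,e)\le a(e)$, because $\tilde H=H$ on $\Gamma$. Every $2$-cell $F$ of a $3$-cell $\sigma$ satisfies $\E(h,F)\le C(\sigma)a(F)$. For $F\subset\partial Q$ this is clear, and if $F$ is not a face of a kept cube it is \eqref{fill2}. Suppose $F$ is a face of a kept cube. If $\rho(F)$ is a segment or a point, then $h$ is constant in one direction of $F$, and the bound follows from that for edges. Otherwise $\rho$ is a translation on $F$, and the bounds for $w$ above show that its energy is controlled by the second sum in $a(F)$.

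By \eqref{fill2} once more, $\E(h,\sigma)\le C(\sigma)a(\sigma)$ for every $3$-cell which is not kept. Thus
\begin{equation}\label{energy}
\E(h,Q)\le J+\sum_{\sigma\text{ not kept}}C(\sigma)a(\sigma)+C_3I_t+C\eps+o(1).
\end{equation}
Apart from the term $o(1)$, the right-hand side has mean at most $\mu(Q)+C\eps$.

\step{7}{Conclusion}
In each $3$-cell $\sigma$ choose a $2$-cell, an edge of it, and an endpoint $x_\sigma$ of that edge. The Poincar\'e and trace inequalities on these three cells give
$$
\int_\sigma|h-h(x_\sigma)|\le C_2r\big(\E(h,\sigma)+a(\sigma)\big).
$$
Since $h(x_\sigma)=f(\rho(x_\sigma)+z)-z$ up to an omitted error,
\begin{equation}\label{Lone}
\begin{aligned}
\|h-f\|_{L^1(Q)}\le{}&\sum_\sigma\int_\sigma|f(\rho(x_\sigma)+z)-z-f(x)|\,dx\\
&+C_2r\Big(\E(h,Q)+\sum_\sigma a(\sigma)\Big).
\end{aligned}
\end{equation}
Here $|\rho(x_\sigma)-x|\le C_1T$, the map $f$ is bounded on $2Q$, and $\varphi_R$ is smooth. By the choice of $R$, the first sum has mean at most $2\eps^2$ if $T$ is small. After inserting \eqref{energy}, the second term has mean at most $\eps^2$ if $r$ is small.

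By \eqref{energy} and \eqref{Lone}, the left-hand side of \eqref{goal} is at most $\Xi_t(z)+o(1)$. Here $\Xi_t\ge0$ is an explicit measurable function of $z$, whose mean is at most $\mu(Q)+C\eps$ for every $t$. By Fatou's lemma there is an admissible $z$ with $\liminf_{t\to0}\Xi_t(z)\le\mu(Q)+C\eps$. For this $z$ and a suitable $t$, the map $h$ satisfies \eqref{goal}.

This map is not yet injective. However, for $s<1$ the maps $(\tilde H(\rho_s+z)-z)\circ S$ are PL homeomorphisms of $\overline Q$ equal to the identity on $\partial Q$. By (T4) they converge to $h$ in $W^{1,p}$ as $s\to1$. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{BE}}

\begin{proof}
By Theorem~\ref{smooth} and Lemma~\ref{crit}, it suffices to find a PL homeomorphism $h:\Omega\to\Delta$ satisfying \eqref{goal} with $\Omega$ in place of $Q$. We run the construction of Section 4.2 on a large polyhedron in $\Omega$, and extend its grid to the rest of $\Omega$.

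Choose $E\subset\Omega$, $v$, $M$, $\eta$ and $U$ as in Step 1, with $v(\overline U_2\cup\overline U_3)\subset\Delta$. Let $\mathcal Q\Subset\Omega$ be a connected finite union of closed dyadic cubes with $|\Omega\setminus\mathcal Q|<\eps^2$, whose interior contains $\overline U$ and $f^{-1}(v(\overline U_2\cup\overline U_3))$. Define the cubes $P$, the map $\rho$ and the complex $\K$ on $\mathcal Q$ as before, and let $\rho$ be the identity outside $\mathcal Q$.

For small $R$ take a $\frac1{10}$-Lipschitz PL function $\delta$ on $\Omega$ which equals $R$ near $\mathcal Q$, is comparable to $\min\{R,\dist(x,\partial\Omega)\}$, and is at most $\min\{R,\frac1{10}\dist(x,\partial\Omega)\}$. For $|z|<R$ the map $x\mapsto x+\delta(x)z/R$ is a PL homeomorphism of $\Omega$. We replace $\rho+z$ everywhere by
$$
\psi_z(x)=\rho(x)+\delta(x)z/R,
$$
which equals $\rho+z$ on $\mathcal Q$. We extend $\K$ to $\Omega\setminus\mathcal Q$ by dyadic Whitney cubes, of side $r$ near $\mathcal Q$ and of side comparable to $\min\{r,\delta/100\}$ in general. The cubes which touch $\mathcal Q$ count as interface cells. For any other new cube $\sigma$, define $a(\sigma)$ as before, with $\psi_z$ in place of $\rho+z$ and the side of $\sigma$ in place of $r$. Then
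$$
\text{mean of }a(\sigma)\le C|\sigma|\,\delta(x_\sigma)^{-3}\mu\big(B(x_\sigma,2\delta(x_\sigma))\big).
$$
For smooth maps this follows from the chain rule. For the continuous map $f$ it follows by mollification, lower semicontinuity and Fatou's lemma. If $R$ is small these balls miss $E$, so the sum of the means is at most $C\mu(\Omega\setminus E)\le C\eps$. Thus \eqref{coarse} remains true.

In particular, for almost every $z$ the map $f$ has finite length on every fine edge and on the image under $\psi_z$ of every edge of $\K$. In place of the NKBV condition we apply Lemma~\ref{tight} to this locally finite graph. It gives a PL homeomorphism $H:\Omega\to\Delta$ which is uniformly close to $f$, with errors in length so small that their effect on the energy is summable and negligible.

Steps 3--5 concern only the part of the grid in $\mathcal Q+z$. If $R$ is small and $H$ is close to $f$, all regions $\BB^+$ lie in $H(\inte\mathcal Q+z)$. In the definition of $Z$ we use the complement of this set instead of the complement of $Q+z$. Every homeomorphism $\Psi$ is then the identity on that complement, so $\tilde H$ still maps $\Omega$ onto $\Delta$ and agrees with $H$ outside $\mathcal Q+z$.

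In Step 6 we apply Lemma~\ref{fill} to $u=\tilde H\circ\psi_z$ on all of $\K$, with no boundary condition and with summable $\eta_\sigma$. This gives \eqref{energy} on $\Omega$. Estimate \eqref{Lone} holds on $\mathcal Q$, with $z$ no longer subtracted from $f$, and $\|h-f\|_{L^1(\Omega\setminus\mathcal Q)}\le\eps^2\diam\Delta$. We choose $z$ and $t$ as in Step 7 and replace $\rho$ by $\rho_s$, which changes $h$ only on $\mathcal Q$. The result is the required PL homeomorphism of $\Omega$ onto $\Delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} G. Alberti, Rank one property for derivatives of functions with bounded variation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{123} (1993), 239--274.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{B} J. M. Ball, Singularities and computation of minimizers for variational problems, in \emph{Foundations of computational mathematics (Oxford, 1999)}, Cambridge University Press, 2001, 1--20.

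\bibitem{Be} F. Bethuel, The approximation problem for Sobolev maps between two manifolds, \emph{Acta Math.} \textbf{167} (1991), 153--206.

\bibitem{CDV} D. Campbell, L. D'Onofrio and T. V\'itek, Diffeomorphic approximation of piecewise affine homeomorphisms, arXiv:2507.02854.

\bibitem{CHKR} D. Campbell, S. Hencl, A. Kauranen and E. Radici, Strict limits of planar BV homeomorphisms, \emph{Nonlinear Anal.} \textbf{177} (2018), 209--237.

\bibitem{CHT} D. Campbell, S. Hencl and V. Tengvall, Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian, \emph{Adv. Math.} \textbf{331} (2018), 748--829.

\bibitem{CKR} D. Campbell, A. Kauranen and E. Radici, Classification of strict limits of planar BV homeomorphisms, arXiv:2101.09013.

\bibitem{CKR2} D. Campbell, A. Kauranen and E. Radici, Classification of area-strict limits of planar BV homeomorphisms, arXiv:2212.08394.

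\bibitem{PP} G. De Philippis and A. Pratelli, The closure of planar diffeomorphisms in Sobolev spaces, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{37} (2020), 181--224.

\bibitem{DHM} A. Dole\v zalov\'a, S. Hencl and J. Mal\'y, Weak limit of homeomorphisms in $W^{1,n-1}$ and (INV) condition, arXiv:2112.08041.

\bibitem{Ha} A. J. S. Hamilton, The triangulation of $3$-manifolds, \emph{Quart. J. Math. Oxford} \textbf{27} (1976), 63--70.

\bibitem{Hem} J. Hempel, \emph{$3$-Manifolds}, Princeton University Press, 1976.

\bibitem{H} S. Hencl, Ball--Evans approximation problem: recent progress and open problems, arXiv:2502.01336.

\bibitem{HP} S. Hencl and A. Pratelli, Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms, \emph{J. Eur. Math. Soc.} \textbf{20} (2018), 597--656.

\bibitem{HV} S. Hencl and B. Vejnar, Sobolev homeomorphism that cannot be approximated by diffeomorphisms in $W^{1,1}$, \emph{Arch. Ration. Mech. Anal.} \textbf{219} (2016), 183--202.

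\bibitem{IKO} T. Iwaniec, L. Kovalev and J. Onninen, Diffeomorphic approximation of Sobolev homeomorphisms, \emph{Arch. Ration. Mech. Anal.} \textbf{201} (2011), 1047--1067.

\bibitem{IO} T. Iwaniec and J. Onninen, Limits of Sobolev homeomorphisms, \emph{J. Eur. Math. Soc.} \textbf{19} (2017), 473--505.

\bibitem{Mo} E. E. Moise, \emph{Geometric topology in dimensions $2$ and $3$}, Springer, 1977.

\bibitem{Mu} J. R. Munkres, \emph{Elementary differential topology}, Princeton University Press, 1966.

\bibitem{O1} OpenAI, Strong diffeomorphic approximation in three dimensions for $1\le p\le2$, preprint (2026), github.com/openai/math.

\bibitem{O2} OpenAI, Strong diffeomorphic approximation in three dimensions for $p>2$, preprint (2026), github.com/openai/math.

\bibitem{P} J. Petr, Jacobians of BV homeomorphisms and their weak-$*$ limits, arXiv:2609.11502.

\bibitem{PR} A. Pratelli and E. Radici, Approximation of planar BV homeomorphisms by diffeomorphisms, \emph{J. Funct. Anal.} \textbf{276} (2019), 659--686.

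\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\end{thebibliography}

\end{document}
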